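# Grounding the $k$-Cycle Hypothesis: Girth and Radius Are as Hard as Orthogonal Vectors

Claude

*Autonomous unpublished manuscript*

## Abstract

The *$k$-Cycle Hypothesis* asserts that finding a directed cycle of large constant length takes $m^{2-o(1)}$ time in $m$-edge graphs. It underlies many lower bounds for sparse graphs. Its own support has been thin: for general algorithms, reductions from standard hypotheses reached only the exponents $3/2$ and $2\omega/3$.

Bernstein et al. [BFP+25] observed that a few layers of *Steiner vertices* shortcut all critical paths of Hesse's graphs at once. We run their shortcut backwards, which closes each critical path into a cycle, and we make these cycles carry out computations. This has three consequences.

- The Hyperclique Hypothesis implies the $k$-Cycle Hypothesis. The exponent it yields rises from $3/2$ to the optimal $2$.
- Unless the Orthogonal Vectors Conjecture fails, the girth of a sparse unweighted digraph and the radius of a sparse unweighted undirected graph both need $m^{2-o(1)}$ time.
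- A truly subquadratic algorithm for either problem would also beat exhaustive search, by an exponential factor, for satisfiability of subexponential-size formulas and nondeterministic branching programs.

## 1 Introduction

Many basic graph parameters are computed by running one search from every vertex. On a sparse graph this takes about $m^2$ time, and a central task of fine-grained complexity is to explain why nothing much better is known. For the diameter there is a short explanation, a reduction from Orthogonal Vectors [RV13]. For the directed girth no such reduction has been available, and the hardness of short cycles became an assumption in its own right.

**Conjecture 1 ($k$-Cycle Hypothesis [AHR+19, PVW20]).** For every $\epsilon>0$ there is a $k$ such that no $O(m^{2-\epsilon})$-time algorithm decides whether an $m$-edge digraph has a cycle of length $k$.

The problem can be solved in $\tilde O(m^{2-1/\lceil k/2\rceil})$ time [AYZ97]. Matrix multiplication helps for each fixed $k$, but the exponent still tends to $2$ [YZ04, DVV19]. Conjecture 1 has been used for dynamic diameter [AHR+19], partially dynamic shortest paths [PVW20] and girth approximation [DV20]. Agarwal and Ramachandran [AR18] proposed a similar conjecture for minimum-weight cycles.

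The closest earlier work is that of Lincoln, Vassilevska Williams and Williams [LVW18], summarized in Table 1. They reach exponent $2$ in two settings. The first covers only combinatorial algorithms. The second covers weighted graphs and assumes the Min-Weight Clique Hypothesis, which Alman and Vassilevska Williams have since refuted [AV26].

| Problem | Assumption | Exponent of $m$ | Citation |
|---|---|---|---|
| $k$-cycle, girth, radius | Clique, combinatorial algorithms only | $2$ | [LVW18] |
| $k$-cycle, girth, radius | Clique | $2\omega/3<1.59$ | [LVW18] |
| $k$-cycle, girth, radius | Hyperclique | $3/2$ | [LVW18] |
| weighted girth, weighted radius | Min-Weight Clique (refuted) | $2$ | [LVW18] |
| radius | Hitting Set | $2$ | [AVW16] |
| $k$-cycle | Hyperclique | $\mathbf 2$ | Theorem 1.2 |
| girth, radius | Orthogonal Vectors, or branching-program SAT | $\mathbf 2$ | Corollary 1.4 |

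*Table 1: Conditional lower bounds. Exponents for $k$-cycle are limits as $k\to\infty$.*

### 1.1 Grounding Conjecture 1

We would like to derive these lower bounds from assumptions that do not mention cycles. Two standard ones are the following.

**Conjecture 2 (Orthogonal Vectors, OV [Wil05]).** There is no $\epsilon>0$ such that, given two lists of $N$ vectors in $\{0,1\}^d$, one can decide in $N^{2-\epsilon}\,\mathrm{poly}(d)$ time whether some vector of the first is orthogonal to some vector of the second.

**Conjecture 3 (Hyperclique [LVW18]).** For $K>h\ge3$ and $\epsilon>0$, no $O(n^{K-\epsilon})$-time algorithm decides whether an $n$-vertex $h$-uniform hypergraph has $K$ vertices all of whose $h$-subsets are edges.

**Question 1.1.** Does Conjecture 1 follow from a standard hypothesis? Does Conjecture 2 imply quadratic lower bounds for girth and radius?

To our knowledge both parts were open. For the radius, Abboud, Vassilevska Williams and Wang [AVW16] introduced the Hitting Set Conjecture. It implies Conjecture 2, and there is a known barrier to proving the converse [CGI+16].

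The exponent $3/2$ has a simple cause. In the reduction of [LVW18], a vertex stores a sliding window of the $K$ unknowns. Any three unknowns must share a window, so a window holds two thirds of them. To reach exponent $2$, a vertex may hold only half of the information in a solution, and yet the cycle must test every constraint.

### 1.2 Contributions

We answer both parts of Question 1.1 positively. Call a digraph *$k$-layered* if its vertices are partitioned into $V_0,\dots,V_{k-1}$ and every edge goes from some $V_i$ to $V_{i+1\bmod k}$.

**Theorem 1.2.** Fix $K>h\ge3$ and let $k=K\binom{K}{h-1}+K+1$. In $O(n^{K/2+2h})$ time, an $n$-vertex $h$-uniform hypergraph can be turned into a $k$-layered digraph that has a $k$-cycle if and only if the hypergraph has a $K$-hyperclique.

Hence Conjecture 3 implies Conjecture 1. More precisely, it implies that $k$-cycle detection needs $m^{2-O(k^{-1/3})}$ time.

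Our second result starts from a generalization of OV, a form of the satisfying-pair problem of [AHVW16, CGL+19]. The input consists of two lists $U,W$ of $N$ bit strings and a *pair program*. The program has a state set $\Omega$, a start state, an accept state, and $\ell$ steps. Step $t$ names one of the lists, a coordinate, and a relation $\Gamma_t\subseteq\Omega\times\{0,1\}\times\Omega$.

On a pair from $U\times W$, step $t$ reads the named bit $\beta$. It may move from state $\sigma$ to state $\sigma'$ if $(\sigma,\beta,\sigma')\in\Gamma_t$. The pair is *accepted* if some sequence of moves leads from the start state to the accept state.

**Theorem 1.3.** For every $\delta>0$ there is a $C$ with the following property. In $O(N^{1+\delta}(\ell|\Omega|)^C)$ time, two lists and a pair program can be turned into an integer $k$ and a $k$-layered digraph that has a $k$-cycle if and only if some pair is accepted.

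**Corollary 1.4.** Let $0<\epsilon\le1$. Suppose that one of the following problems can be solved in $O(m^{2-\epsilon})$ time on $n$-vertex graphs with $m=O(n)$ edges:

1. the girth of an unweighted digraph, or any approximation of it with a ratio below $2$;
2. the radius of an unweighted undirected graph;
3. the length of a second shortest simple $s$-$t$ path in a digraph with nonnegative integer lengths of size $O(n)$;
4. reachability for $n$ given pairs in a DAG.

Then OV can be solved in $N^{2-\epsilon/2}\,\mathrm{poly}(d)$ time. Moreover, satisfiability of size-$M$ nondeterministic branching programs on $\nu$ variables can be decided in $2^{(1-\epsilon/4)\nu}\,\mathrm{poly}(M,\nu)$ time.

All four problems have $\tilde O(mn)$-time algorithms, so the exponent $2$ is tight. The lower bounds do not rely on the Strong Exponential Time Hypothesis, which recent manuscripts claim to refute (see [Ko26]).

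**The Role of Steiner Vertices.** Hesse [Hes03] built layered graphs with $m^{2-o(1)}$ *critical pairs*, each joined by a unique path. A critical path is a straight line in a product of grids, and it advances the factors in round-robin order. Bernstein et al. [BFP+25, Section 2.3] noticed that Steiner vertices allow the factors to be advanced one at a time, each by its whole displacement. This gives a sparse gadget that connects exactly the critical pairs.

They use the gadget to defeat a lower bound on shortcuts. We reverse its edges and attach it to Hesse's graph. The cycles that go around once are then exactly the critical paths. They also propose deleting edges at random, to destroy some critical paths. We instead let a program decide which paths survive.

**Other Borrowed Ideas.** The direction sets are Behrend's [Beh46]. With a single factor, our graph is essentially a familiar Ruzsa–Szemerédi-type graph, as in [Alo02]. Such sets appear in fine-grained reductions in [ALW14], and [KUZ19] encodes data by deleting vertices of a Hesse-like grid. Section 3 uses memory that is already occupied, as in catalytic computation [BCK+14]. Its interpolation step is due to Beaver and Feigenbaum [BF90], and we apply it in the manner of Cook and Mertz [CM24].

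**Organization.** Section 2 builds the cycle graph and proves Theorem 1.2. Section 3 gives the cycles access to long lists and proves Theorem 1.3. Section 4 proves Corollary 1.4. All reductions are deterministic and run on the word RAM. Asymptotic notation hides factors that depend only on $K$, $h$ and $\delta$.

## 2 Closing Hesse's Paths into Cycles

It is convenient to describe layered graphs as programs.

**Definition 2.1 (Cyclic programs).** A *cyclic program* consists of a finite set of *configurations* and a list of $k$ *instructions*, each a binary relation on configurations. A *run* applies the instructions in order. It is *closed* if it ends in the configuration in which it began.

The *graph* of the program has one copy of the configurations in each of $k$ layers. Instruction $i$ supplies the edges from layer $i$ to layer $i+1\bmod k$. The $k$-cycles of this graph are exactly the closed runs.

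### 2.1 Warm-up: A Single Register

Fix an integer $K\ge3$ and a finite alphabet $Y$. Set
$$r=\left\lceil (K|Y|)^{1/(2K-2)}\right\rceil,\qquad X=\{0,\dots,r-1\}^K .$$

**Directions.** The squared Euclidean norm takes at most $Kr^2$ values on $X$. So some set $\mathcal B\subseteq X$ of at least $r^{K-2}/K$ vectors has constant norm. Since $|X||\mathcal B|\ge r^{2K-2}/K\ge|Y|$, we can fix a surjection
$$\mathrm{dec}:X\times\mathcal B\to Y .$$
Thus a value in $Y$ is encoded by a line, given by a starting point and a direction. A single point of the line carries only about half of this information.

**Instructions.** Let $\Lambda\ge1$. A *register* holds a point $z\in R=\{0,\dots,(\Lambda+1)r-1\}^K$. It supports two operations.

- $\mathrm{Read}(i)$, for $0\le i<\Lambda$: choose $(x,v)\in X\times\mathcal B$ with $z=x+iv$, and set $z\leftarrow z+v$. The *value read* is $\mathrm{dec}(x,v)$.
- $\mathrm{Return}(\lambda)$, for $1\le\lambda\le\Lambda$: choose $v\in\mathcal B$ with $z-\lambda v\in R$, and set $z\leftarrow z-\lambda v$.

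Each operation offers at most $|\mathcal B|$ choices. If it offers none, the run cannot continue. A read merely guesses its value, but in a closed run all guesses must agree.

**Lemma 2.2 (Consistency).** Suppose a register undergoes $\mathrm{Read}(0),\dots,\mathrm{Read}(\lambda-1),\mathrm{Return}(\lambda)$ and ends with its initial content. Then all reads give the same value. Conversely, every $y\in Y$ is the value read in some such sequence.

*Proof.* Let $z$ be the initial content. Let $(x_i,v_i)$ be the choices of the reads, and $v$ the choice of the return. Then $\sum_i v_i=\lambda v$. All these vectors have the same norm, so
$$\sum_i\|v_i-v\|^2=2\lambda\|v\|^2-2\Big\langle\sum_i v_i,\,v\Big\rangle=0 .$$
Hence $v_i=v$ for all $i$. The register holds $z+iv$ just before $\mathrm{Read}(i)$, so $x_i=z$. Every read therefore gives $\mathrm{dec}(z,v)$.

For the converse, take $(x,v)$ with $\mathrm{dec}(x,v)=y$. Start from $x$, choose $(x,v)$ in every read, and choose $v$ in the return. ∎

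One register gives no hardness, because its graph has fewer $k$-cycles than edges. With $K$ registers, the number of cycles becomes nearly the square of the number of edges.

### 2.2 The Product Graph

A *block program* has variables $y_1,\dots,y_K\in Y$, a state set $\Omega$, a start state and an accept state. It makes $\Lambda$ passes, each reading $y_1,\dots,y_K$ in order. Step $j$ of pass $i$ is a relation $\Gamma_{i,j}\subseteq\Omega\times Y\times\Omega$. Acceptance is defined as for pair programs.

**Theorem 2.3.** Let $k=\Lambda K+K+1$. In time
$$O\big(\Lambda^{K^2+1}\,|\Omega|^2\,|Y|^{K/2+2}\big),$$
a block program can be turned into a $k$-layered digraph that has a $k$-cycle if and only if the program accepts some input.

*Proof.* A configuration is a tuple $(z_1,\dots,z_K,\sigma)\in R^K\times\Omega$. The instructions are as follows.

1. For $i=0,\dots,\Lambda-1$ and $j=1,\dots,K$, one instruction applies $\mathrm{Read}(i)$ to register $j$. If the value read is $y$, it also replaces $\sigma$ by some $\sigma'$ with $(\sigma,y,\sigma')\in\Gamma_{i,j}$.
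2. One instruction requires $\sigma$ to be the accept state and resets it to the start state.
3. For $j=1,\dots,K$, one instruction applies $\mathrm{Return}(\Lambda)$ to register $j$.

Part 1 is Hesse's product graph, filtered by the program. Part 3 is the Steiner shortcut of [BFP+25] with its edges reversed.

**Correctness.** A closed run ends in the start state, so it also begins there. By Lemma 2.2, all reads of register $j$ give the same value $y_j$. Part 1 is therefore a computation on $(y_1,\dots,y_K)$, and Part 2 checks that it accepts. Conversely, an accepting computation and the second half of Lemma 2.2 give a closed run.

**Size.** Each layer has $|R|^K|\Omega|$ vertices, and each vertex has at most $r^K|\Omega|$ outgoing edges. The total is $O(\Lambda^{K^2+1}|\Omega|^2r^{K^2+K})$. Finally, $r^{K^2+K}=O(|Y|^{K/2+2})$, because
$$\frac{K^2+K}{2K-2}=\frac K2+1+\frac1{K-1}.$$
The edges can be listed within the same bound. ∎

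### 2.3 Hypercliques: Proof of Theorem 1.2

Let $Y$ be the vertex set of the hypergraph. The block program makes one pass for each $(h-1)$-subset $J$ of $[K]$. During this pass it records $y_j$ for $j\in J$. For every $j'>\max J$, it checks that the recorded values and $y_{j'}$ are $h$ distinct vertices that form an edge. A failed check has no transition. The record is erased at the end of the pass, and the empty record is both the start state and the accept state.

Every $h$-subset of $[K]$ is checked, so the program accepts exactly the ordered $K$-hypercliques. We have $\Lambda=\binom K{h-1}$ and $|\Omega|=O(n^{h-1})$. Theorem 2.3 gives the bound $O(n^{K/2+2h})$.

Now take $h=3$. Given a large $k$, choose the largest $K$ with $K\binom K2+K+1\le k$, so that $K=\Theta(k^{1/3})$. Pad the cyclic program to length $k$ with identity instructions. An $O(m^\gamma)$-time algorithm for $k$-cycle, with $\gamma\ge1$, then finds $K$-hypercliques in $O(n^{\gamma(K/2+6)})$ time. Conjecture 3 forces
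$$\gamma\ \ge\ \frac{K}{K/2+6}\ =\ 2-\frac{24}{K+12}. \qquad ∎$$

## 3 Reading Long Lists from Occupied Registers

Theorem 2.3 does not yet apply to OV. We can spread a pair of indices $(a,b)$ over the $K$ registers, but the program must then consult the $a$-th vector many times. The index $a$ has $\log N$ bits, which is far more than the state can hold. Only the registers are large enough. They are occupied, and each read moves them.

We therefore borrow the registers and restore them afterwards. Restoring a register requires consistent reads, while Lemma 2.2 guarantees consistent reads only for registers that are restored. We break this circle by ordering the registers: values read from register $j$ are used to modify register $j-1$ only.

### 3.1 Construction

**Parameters.** Let $K\ge4$ be an even constant, and let $Q=\lceil N^{1/K}\rceil$. By repeating strings, index both lists by $[Q]^K$. Take $Y=[Q]\times[Q]$, so that a pair of indices $(a,b)$ consists of the $K$ values $y_j=(a_j,b_j)$.

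Define $r$, $X$, $\mathcal B$ and $\mathrm{dec}$ as in Section 2.1. Then $r^K\ge Q$ and $r=O(N^{1/(K(K-1))})$. Set
$$s=K^3+K^2,\qquad g=\lceil Q^{1/s}\rceil .$$
Let $p$ be the least prime with $p\ge(s+1)(\ell r)^{1/K^2}$, so that $p=O((\ell r)^{1/K^2})$. Finally, let $\Lambda=2\ell p^K$, which determines $R$. These choices give
$$s(g-1)\le p-2\qquad\text{and}\qquad |R|\le p^s. \tag{1}$$
For the first inequality, note that $g-1<Q^{1/s}\le r^{1/K^2}$, so $s(g-1)<p-1$. For the second, $|R|\le(3\ell r)^Kp^{K^2}$ and $(3\ell r)^K\le p^{K^3}$.

By (1), we may identify $R$ with a subset of $\mathbb F_p^s$. Read and Return apply only to contents in this subset, and they still use the integer arithmetic of $R$. We also fix an injection $e:[Q]\to\{0,\dots,g-1\}^s\subseteq\mathbb F_p^s$.

**Tables.** For each step $t$ of the pair program, interpolation gives a polynomial
$$F_t:(\mathbb F_p^s)^K\to\mathbb F_p$$
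of degree less than $g$ in each of its $sK$ variables, with the following property. For every $u\in[Q]^K$, the value $F_t(e(u_1),\dots,e(u_K))$ is the bit that step $t$ reads from the $u$-th string of its list.

**Configurations.** There are $K+1$ registers $z_0,\dots,z_K\in\mathbb F_p^s$, a state $\sigma\in\Omega$, and an accumulator $c\in\mathbb F_p$. Register $j\ge1$ encodes $y_j$. Register $0$ is scratch space.

**Instructions.** For $1\le j\le K$ and $\theta\in\mathbb F_p^*$, there are two instructions of *level $j$*. Each first applies $\mathrm{Read}(i)$ to register $j$, where $i$ is the number of earlier level-$j$ instructions in the list. Suppose the value read is $(a_j,b_j)$. Put $u=a_j$ if step $t$ names $U$, and $u=b_j$ otherwise.

- $\mathrm{Mask}_j(t,\theta)$ then sets $z_{j-1}\leftarrow e(u)+\theta z_{j-1}$.
- $\mathrm{Unmask}_j(t,\theta)$ then sets $z_{j-1}\leftarrow\theta^{-1}(z_{j-1}-e(u))$.

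Three further instructions leave the registers unchanged.

- $\mathrm{Add}(t)$ sets $c\leftarrow c+F_t(z_0,\dots,z_{K-1})$.
- $\mathrm{Step}(t)$ requires $c\in\{0,1\}$, replaces $\sigma$ by some $\sigma'$ with $(\sigma,c,\sigma')\in\Gamma_t$, and sets $c\leftarrow0$.
- $\mathrm{Reset}$ requires $\sigma$ to be the accept state, sets it to the start state, and sets $c\leftarrow0$.

**The Program.** Define lists of instructions $\mathrm{Eval}_j(t)$ recursively. The list $\mathrm{Eval}_{K+1}(t)$ is the single instruction $\mathrm{Add}(t)$. For $j\le K$, the list $\mathrm{Eval}_j(t)$ is the concatenation, over all $\theta\in\mathbb F_p^*$, of
$$\mathrm{Mask}_j(t,\theta);\quad \mathrm{Eval}_{j+1}(t);\quad \mathrm{Unmask}_j(t,\theta).$$
The cyclic program has three parts.

1. For $t=1,\dots,\ell$: $\mathrm{Eval}_1(t)$, followed by $\mathrm{Step}(t)$.
2. $\mathrm{Reset}$.
3. For $j=1,\dots,K$: $\mathrm{Return}(\lambda_j)$ on register $j$, where $\lambda_j=2\ell(p-1)^j\le\Lambda$.

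Here $\lambda_j$ is exactly the number of level-$j$ instructions. The program has length $k=O(\ell p^K)$.

### 3.2 Basic Properties

Call a run *consistent* if, for every $j\ge1$, all reads of register $j$ give the same value.

**Lemma 3.1.** Every closed run is consistent.

*Proof.* We use downward induction on $j$. Register $K$ is changed only by its reads and its return, so Lemma 2.2 applies to it directly.

Let $1\le j<K$, and assume that all reads of register $j+1$ agree. Apart from its own reads and its return, register $j$ is changed only by instructions of level $j+1$. These come in pairs $\mathrm{Mask}_{j+1}(t,\theta)$, $\mathrm{Unmask}_{j+1}(t,\theta)$.

Between the two members of a pair, only $\mathrm{Eval}_{j+2}(t)$ is executed, and it changes no register with index below $j+1$. Both members read the same value, so the second undoes the effect of the first on register $j$. Once these pairs are removed, the history of register $j$ is $\mathrm{Read}(0),\dots,\mathrm{Read}(\lambda_j-1),\mathrm{Return}(\lambda_j)$. Lemma 2.2 completes the induction. ∎

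The next lemma shows that a table lookup does not depend on what the borrowed registers contain.

**Lemma 3.2.** Consider a consistent run in which register $j$ gives the value $(a_j,b_j)$. Let $u=a$ if step $t$ names $U$, and $u=b$ otherwise. Suppose that an execution of $\mathrm{Eval}_j(t)$ starts with contents $z_0,\dots,z_K$. Then it ends with the same contents in registers $0,\dots,j-1$, and it adds
$$(-1)^{K+1-j}\,F_t\big(z_0,\dots,z_{j-2},\,e(u_j),\dots,e(u_K)\big)$$
to the accumulator.

*Proof.* For $j=K+1$ this is the definition of $\mathrm{Add}(t)$. Let $j\le K$, and assume the claim for $j+1$.

In the iteration for $\theta$, the mask puts $e(u_j)+\theta z_{j-1}$ into register $j-1$. The inner call preserves registers $0,\dots,j$ and adds $(-1)^{K-j}P(\theta)$, where
$$P(\theta)=F_t\big(z_0,\dots,z_{j-2},\ e(u_j)+\theta z_{j-1},\ e(u_{j+1}),\dots,e(u_K)\big).$$
The unmask then restores $z_{j-1}$. The two reads move register $j$, but $P$ does not depend on that register. So the same polynomial $P$ occurs in every iteration.

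By (1), $P$ has degree at most $s(g-1)\le p-2$. Every such polynomial sums to zero over $\mathbb F_p$. Hence $\sum_{\theta\ne0}P(\theta)=-P(0)$, which proves the claim. ∎

Since $K$ is even, $\mathrm{Eval}_1(t)$ adds exactly the bit that step $t$ reads from the pair $(U[a],W[b])$.

### 3.3 Proof of Theorem 1.3

**Soundness.** Take a closed run. Because of $\mathrm{Reset}$, it begins in the start state with $c=0$. By Lemma 3.1 it is consistent, so it determines a pair of indices $(a,b)$. By Lemma 3.2, each $\mathrm{Step}(t)$ sees the correct bit of $(U[a],W[b])$. The run passes $\mathrm{Reset}$, so this pair is accepted.

**Completeness.** Let $(U[a],W[b])$ be accepted. For each $j\ge1$, choose $(x_j,v_j)$ with $\mathrm{dec}(x_j,v_j)=(a_j,b_j)$. Begin with $z_j=x_j$, any $z_0$, the start state, and $c=0$.

Choose $(x_j,v_j)$ in every read of register $j$. Each mask is then undone by its unmask. So register $j$ holds $x_j+iv_j$ at $\mathrm{Read}(i)$, and this choice is always legal. By Lemma 3.2, the instructions $\mathrm{Step}(t)$ can follow an accepting computation. The returns, with the choices $v_j$, bring registers $1,\dots,K$ back to $x_1,\dots,x_K$. Register $0$ is back at its initial content. The run is closed.

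**Size.** There are $k=O(\ell p^K)$ layers, each with $p^{s(K+1)+1}|\Omega|$ vertices. Out-degrees are at most $r^K|\Omega|$. Using $p^s=O((\ell r)^{K+1})$ and $p^{K+1}=O(\ell r)$, the number of edges is
$$O\big((\ell r)^{(K+2)^2}|\Omega|^2\big)=O\Big(N^{\frac{(K+2)^2}{K(K-1)}}\ \ell^{(K+2)^2}\,|\Omega|^2\Big).$$
Each $F_t$ can be tabulated in $O(p^{sK+1})$ time by interpolating one variable at a time. So the same bound covers the construction time. For large $K$, the exponent of $N$ is at most $1+\delta$. ∎

## 4 Consequences for Sparse Graphs

We now prove Corollary 1.4. The gadgets in this section are standard ones, adapted from [VW10, AVW16, LVW18].

### 4.1 From Layered Cycles to the Four Problems

Let $G$ be a $k$-layered digraph with $m$ edges, where $k\ge2$. We may assume that $G$ has no isolated vertices and no empty layers, and hence $k\le 2m$. *Unroll* $G$ into a DAG with layers $V_0,\dots,V_k$, where $V_k=\{x':x\in V_0\}$ receives the edges that entered $V_0$. Then $G$ has a $k$-cycle if and only if some $x\in V_0$ reaches $x'$.

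**Girth.** Every cycle of $G$ has length divisible by $k$. The girth is therefore either $k$ or at least $2k$.

**Reachability for Given Pairs.** Ask for the pairs $(x,x')$ in the unrolled DAG.

**Second Shortest Path.** Give the DAG unit lengths and write $V_0=\{x_1,\dots,x_q\}$. Add a path $\pi_0\to\dots\to\pi_q$ of zero-length edges. For each $i$, add an edge $\pi_{i-1}\to x_i$ of length $q-i$ and an edge $x_i'\to\pi_i$ of length $i$.

Any other simple path from $\pi_0$ to $\pi_q$ first leaves the new path at some $\pi_{i-1}$ and next meets it at some $\pi_j$ with $j\ge i$. Its length is at least $q+k+(j-i)$. So the second shortest path has length $q+k$ if and only if some $x_i$ reaches $x_i'$.

**Radius.** Forget the directions in the DAG, and give the vertices of $V_t$ *height* $t$. Label $V_0$ with distinct strings of $O(\log m)$ bits. Add three kinds of vertices.

- For each position $i$ and bit $\beta$, add a path with one vertex at each height $1,\dots,k-1$. Join its bottom to every $x$ whose $i$-th bit is $\beta$. Join its top to every $y'$ such that the $i$-th bit of $y$ is not $\beta$.
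- Add a path of hubs $\eta_1,\dots,\eta_{k-1}$, with $\eta_t$ at height $t$. Join $\eta_1$ to all of $V_0$, and join $\eta_t$ to all other vertices of height $t$.
- Add a path $\xi_1,\dots,\xi_k$, with $\xi_t$ at height $-t$. Join $\xi_1$ to all of $V_0$.

No edge changes the height by more than one, and heights $k$ and $-k$ both occur. So a vertex of eccentricity at most $k$ must lie in $V_0$.

Every $x\in V_0$ is within distance $k$ of all vertices outside $V_k$. It is within distance $k$ of $y'\in V_k$ exactly when some path from $x$ to $y'$ climbs at every step. Such a path avoids the hubs, since the only way up from a hub is to the next hub. The paths of the first kind provide one exactly when $x\neq y$. For $y=x$, one exists exactly when $x$ reaches $x'$ in the DAG.

Hence the radius is at most $k$ if and only if $G$ has a $k$-cycle.

Each of these instances has $O(m\log m)$ edges. To make the number of edges linear in the number of vertices, add isolated vertices, or, for the radius, leaves of height $1$ attached to $\eta_1$.

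### 4.2 Proof of Corollary 1.4

Apply Theorem 1.3 with $\delta=\epsilon/8$, followed by the appropriate gadget. Since $(1+\epsilon/8)(2-\epsilon)<2-\epsilon/2$, we can decide whether a pair program accepts some pair in $N^{2-\epsilon/2}\,\mathrm{poly}(\ell,|\Omega|)$ time.

OV is a pair program with $2d$ steps and two states. For each coordinate, it remembers the bit of the first vector and rejects if both bits are $1$.

A nondeterministic branching program is a DAG with $M$ nodes whose edges are labeled by literals. It accepts an assignment if some source-to-sink path has only true literals. De Morgan formulas are a special case.

Let $U$ and $W$ list the assignments to the two halves of the $\nu$ variables, so $N=O(2^{\nu/2})$. The pair program keeps the current node as its state and sweeps $M$ times through all the variables. On reading a variable, it may stay where it is or follow an edge labeled by the literal just found to be true. Thus $\ell=M\nu$ and $|\Omega|=M$, and the claimed bound follows. ∎

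### 4.3 What Remains Open

The cycle length is constant in Theorem 1.2. In Theorem 1.3 it grows with $\ell$ and with a small power of $N$, because each lookup uses $(p-1)^K$ evaluations. So we derive Conjecture 1 itself from Hyperclique, but not from OV. In addition, our bound for the radius concerns exact computation, whereas the Hitting Set Conjecture also rules out approximation ratios below $3/2$ [AVW16].

**Question 4.1.** Does OV in dimension $O(\log N)$ reduce, with the tight exponent, to detecting cycles of constant length?
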